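\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ntt}[thm]{}
\newtheorem{rem}[thm]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pl}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\kk}{\mathrm{k}}
\newcommand{\RR}{\mathcal{R}}
\DeclareMathOperator{\Spec}{Spec}

\title{Generalized Rost motives and pure symbols\\ at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Voevodsky conjectured that an element of $\K^M_n(k)/p$ split by a
$\nu_{n-1}$-variety is a pure symbol. We prove this in characteristic $0$,
up to a field extension of degree prime to $p$, for $n=4$ and all but
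finitely many primes $p$. In particular, for these primes the generalized Rost
motives of degree $4$ come from symbols after such an extension.
We obtain the same conclusion in every degree $n$ for sums of $r$ symbols,
provided that $p$ is large in terms of $n$ and $r$.
\end{abstract}

\section{Introduction}

M.~Rost \cite{Ro98} attached to every symbol modulo $2$ a direct summand of
the motive of its norm quadric. The proof of the Bloch--Kato conjecture by
M.~Rost and V.~Voevodsky extends this to any prime $p$: a non-zero symbol in
$\K^M_n(k)/p$ gives an indecomposable Chow motive, the \emph{generalized Rost
motive} of degree $n$ \cite[Sect.~5]{Vo11}. For $p=n=3$, S.~Nikolenko,
N.~Semenov and K.~Zainoulline \cite{NSZ} found such a motive in varieties of
type $\mathrm{F}_4$ by a computation with cycles in which the symbol plays no
part. One is led to ask whether every motive of this kind comes from a symbol.

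Voevodsky's construction uses only a non-zero element
$\alpha\in\K^M_n(k)/p$ and a $\nu_{n-1}$-variety over whose function field
$\alpha$ vanishes (see \ref{conv} for definitions). Rost proved that every
symbol is split by such a variety. Voevodsky conjectured the converse
(\cite[Rem.~5.4]{Vo11}, see also \cite[Sect.~4]{Se16}):
\begin{center}
\emph{an element of $\K^M_n(k)/p$ split by a $\nu_{n-1}$-variety is a symbol.}
\end{center}
For $n=2$ this contains the cyclicity problem for algebras of degree $p$.
We allow field extensions of degree prime to $p$, as is usual for norm
varieties, and prove the following

\begin{thm}\label{main}
There is a constant $p_0$ with the following property. Let $p\ge p_0$ be a
prime and $k$ a field of characteristic $0$. Then every element of
$\K^M_4(k)/p$ split by a $\nu_3$-variety becomes a symbol over a finite
extension of $k$ of degree prime to $p$.
\end{thm}

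Combined with a theorem of Semenov, this identifies the varieties that carry
a special correspondence in the sense of Rost \cite{Ro06}.

\begin{cor}\label{motive}
Let $p\ge p_0$, and let $k$ be a field of characteristic $0$ containing
$\mu_p$. Let $X$ be a smooth projective geometrically irreducible $k$-variety
of dimension $p^3-1$ which has a special correspondence and has no $0$-cycle
of degree prime to $p$. Then over a finite extension of degree prime to $p$
the variety $X$ becomes a norm variety of a non-zero symbol
$\{a_1,a_2,a_3,a_4\}$, and the Rost motive of this symbol is a direct summand
of the motive of $X$ with $\zz_{(p)}$-coefficients.
\end{cor}

Our second theorem holds in all degrees. It also applies to splitting
varieties of smaller dimension.

\begin{thm}\label{short}
For all $n$ and $r$ there is a constant $p_0(n,r)$ with the following
property. Let $p\ge p_0(n,r)$ be a prime, $k$ a field of characteristic $0$
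and $\alpha\in\K^M_n(k)/p$ a sum of $r$ symbols. Assume that $\alpha$ is split
by a $\nu_j$-variety, where $1\le j\le n-1$.

Then over a finite extension of degree prime to $p$ the element $\alpha$ is
divisible by a symbol of length $j$. In particular, for $j=n-1$ it becomes a
symbol.
\end{thm}

We do not prove the whole conjecture. Small primes are not treated. In degree
$n\ge5$ we need either a bound on the number of symbols or a symbol of length
$n-3$ dividing $\alpha$ (Theorem~\ref{depth3}).

Earlier work in this direction leads from a motive to a cohomology class.
This was done by O.~Izhboldin and A.~Vishik \cite{IV00} for quadrics and by
Semenov \cite{Se16} for varieties with a special correspondence; these papers
leave open whether the class is a symbol. For $p=2$, Vishik \cite{Vi25}
detects the isotropy of any projective variety by a symbol, which is defined
over a purely transcendental extension and whose length is not prescribed.
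We know of no earlier result like Theorems \ref{main} and \ref{short} for odd
$p$ and $n\ge4$.

We find the entries of the symbol one at a time. Suppose that
$\alpha=\sigma\beta$ with $\sigma$ a symbol. A point of the splitting variety
over $k(\sqrt[p]{a})$ shows that $\{a\}$ divides $\alpha$, but we need
$\sigma\{a\}$ to divide $\alpha$. The key idea is to choose the point so that
the finitely many functions which account for the vanishing of $\sigma\beta$
take their values in $k$. Such a point is provided by an algebraic analogue of
the Borsuk--Ulam theorem (Proposition~\ref{BU}). Its proof applies the fixed
point formula in cobordism to a cyclic fibre power. The use of cyclic powers
and fixed points goes back to Rost's degree formula and his proof of the norm
principle (see \cite{SJ06,HW09}); related techniques appear in \cite{Vi16} and
\cite{Ha19}.

Section~\ref{prelim} collects facts on norm varieties and cobordism.
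Section~\ref{points} contains the fixed point argument. In
Section~\ref{certs} we introduce certificates of vanishing and show how they
descend. Theorem~\ref{short} is proved in Section~\ref{shortsec}.
Theorem~\ref{main} and Corollary~\ref{motive} are proved in
Section~\ref{longsec}. The numerical inequalities used there are checked in
the Appendix.

\section{Norm varieties and cobordism}\label{prelim}

In this section we fix the notation, state the results of \cite{SJ06},
\cite{HW09} and \cite{LM07} that we need, and introduce the field extensions
used in all later arguments.

\begin{ntt}\label{conv}
Throughout, $p$ is an odd prime, fields have characteristic $0$ and varieties
are integral. Put $\kk_n(F)=\K^M_n(F)/p$. A \emph{symbol of length} $n$ is an
element $\{a_1,\dots,a_n\}$; the symbol of length $0$ is $1$. A variety $X$
\emph{splits} $\alpha\in\kk_n(F)$ if $\alpha_{F(X)}=0$. If $X$ is smooth, then
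by specialization $\alpha$ vanishes over every field over which $X$ has a
point.

For $j\ge1$, a \emph{$\nu_j$-variety} is a smooth projective variety $X$ of
dimension $d=p^j-1$ whose additive Chern number $s_d(X)$, which is always
divisible by $p$, is not divisible by $p^2$. After any field extension some
component of $X$ is again a $\nu_j$-variety.
\end{ntt}

\begin{ntt}\label{special}
A field is \emph{$p$-special} if all its finite extensions have $p$-power
degree. Every field has a \emph{$p$-special closure}, the fixed field of a
Sylow $p$-subgroup of its absolute Galois group. It is a union of finite
extensions of degree prime to $p$.

Let $k$ be $p$-special. Then $\mu_p\subset k$, and the extensions of degree
$p$ have the form $k(\sqrt[p]{a})$. The sequence
\begin{equation}\label{kummer}
\kk_{n-1}(k)\xrightarrow{\ \{a\}\ }\kk_n(k)\longrightarrow
\kk_n(k(\sqrt[p]{a}))
\end{equation}
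is exact by the norm residue theorem and \cite[Prop.~5.2]{Vo03}. A $k$-scheme
with a $0$-cycle of degree prime to $p$ has a rational point. Hence, by the
moving lemma for $0$-cycles, a smooth projective $k$-variety with a rational
point has one in every dense open subset.
\end{ntt}

\begin{ntt}[Norm varieties]\label{norm}
Let $s$ be a non-zero symbol of length $e+1\ge2$ over a field $F_0$ containing
$\mu_p$. There is a $\nu_e$-variety which splits $s$ and has a point over
every $p$-special extension over which $s$ vanishes
(\cite[Thm.~1.21]{SJ06}, \cite[Thm.~0.7]{HW09}). It is called a \emph{norm
variety} of $s$. Taking the residue field of such a point we obtain:

\emph{If a symbol of length at most $e+1$ over $F_0$ vanishes over a
$p$-special extension $F$, then it vanishes over a finitely generated
subextension of $F/F_0$ of transcendence degree at most $p^e-1$.}

This also holds for symbols of length $1$, where one adjoins a $p$-th root.
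\end{ntt}

\begin{ntt}[Degree formula]\label{degree}
Let $\Omega$ denote algebraic cobordism, and let $\LL$ be the Lazard ring
graded by dimension. For a projective scheme $Y$ over a field, the group
$\Omega_*(Y)$ is generated by the smooth projective varieties mapping to $Y$.
Its image in $\LL$ is an ideal $I(Y)$. The generalized degree formula
\cite[Sect.~4.4]{LM07} has the following consequences.
\begin{itemize}
\item[(i)] The ideal $I(Y)$ is generated in dimensions $\le\dim Y$.
\item[(ii)] For a morphism $X\to Y$ of smooth projective varieties with
generic fibre $X_\eta$, the difference $[X]-[X_\eta][Y]$ lies in the ideal
generated by the elements of $I(Y)$ of dimension $<\dim Y$.
\item[(iii)] If there is a rational map $X\dashrightarrow Y$ of smooth
projective varieties, then $I(X)\subset I(Y)$.
\end{itemize}
\end{ntt}

\begin{ntt}\label{minimal}
Let $v_i\in\LL$ be the coefficient of $x^{p^i}$ in the series $[p](x)$ of the
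universal formal group law. For $j\ge1$ consider the prime ideal
$I_j=(p,v_1,\dots,v_{j-1})$. Call a smooth projective variety $Y$
\emph{$j$-minimal} if $[Y]\notin I_j$, while all elements of $I(Y)$ of
dimension $<\dim Y$ lie in $I_j$.

The Landweber--Novikov operations of positive degree send $[Y]$ to elements of
$I(Y)$ of smaller dimension. So the class of a $j$-minimal variety is
primitive in $\LL/I_j$. The primitive elements form the ring $\ff_p[v_j]$ by
\cite{La73}. Therefore
$$
[Y]\equiv c\,v_j^M \pmod{I_j},\qquad \dim Y=M(p^j-1)
$$
for some $c\in\ff_p^\times$ and $M\ge0$. By \ref{degree}(ii), a smooth
projective variety which is generically finite of degree prime to $p$ over a
$j$-minimal variety is $j$-minimal.

The number $s_{p^j-1}$ is divisible by $p^2$ on $I_j$, since it vanishes on
products of positive-dimensional classes. Thus the class of a $\nu_j$-variety
$X$ is not in $I_j$. If $X$ has no closed point of degree prime to $p$, then
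$X$ is $j$-minimal. Indeed, otherwise a $j$-minimal variety of smaller
dimension, hence of dimension $0$, would map to $X$.
\end{ntt}

\begin{lem}\label{generic}
Let $s$ be a non-zero symbol of length $e+1\ge2$ over a field $F$ containing
$\mu_p$. Any $\nu_e$-variety $Z$ which splits $s$ has a point over every
$p$-special extension over which $s$ vanishes.
\end{lem}

\begin{proof}
This is a standard application of Rost's degree formula. Let $X$ be a norm
variety of $s$. It has a point over a $p$-special closure of $F(Z)$. So there
is a smooth projective variety $Z'$ which maps to $X$ and is generically finite
of degree prime to $p$ over $Z$. Since $s\ne0$, both $X$ and $Z$ are
$e$-minimal. By \ref{degree}(ii) the morphism $Z'\to X$ has degree prime to
$p$. Over a $p$-special splitting field choose a rational point of $X$ over
which this morphism is finite and \'etale. Its fibre has a rational point.
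\end{proof}

\begin{ntt}\label{type}
Let $k$ be $p$-special. We say that an extension $K/k$ has \emph{type}
$(j,M)$ if $K$ is a $p$-special closure of $k(Y)$ for a $j$-minimal
$k$-variety $Y$ of dimension at most $M(p^j-1)$. The trivial extension has
every type, and it is the only extension of type $(j,0)$.
\end{ntt}

\begin{lem}\label{tower}
Let $k$ be $p$-special.
\begin{itemize}
\item[\rm(i)] Let $X$ be a smooth projective $k$-variety with
$I(X)\not\subset I_j$ and $\dim X<(M+1)(p^j-1)$. Then there is an extension of
type $(j,M)$ over which every dense open subset of $X$ has a point.
\item[\rm(ii)] Let $K/k$ have type $(j,M)$ and $K'/K$ have type $(j,M')$.
Then every finitely generated $k$-subalgebra $A\subset K'$ has a
$k$-homomorphism to an extension of $k$ of type $(j,M+M')$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose a smooth projective $Y\to X$ of the least dimension with
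$[Y]\notin I_j$. It is $j$-minimal, and $\dim Y\le\dim X$ by \ref{degree}(i).
By \ref{special} a $p$-special closure of $k(Y)$ has the required property.

(ii) Let $Y/k$ and $Y'/K$ be varieties defining the two extensions. Replacing
them by covers of degree prime to $p$, we find a morphism $X\to Y$ of smooth
projective $k$-varieties such that $(X_\eta)_K=Y'$ and $A\subset k(X)$. By
\ref{degree}(ii) we have $[X]\equiv[Y'][Y]\not\equiv0$ modulo $I_j$. Apply (i)
to $X$ and an open subset on which the elements of $A$ are regular.
\end{proof}

We use (ii) as follows: if finitely many non-zero elements satisfying finitely
many identities, for instance in Milnor $\K$-theory, exist over $K'$, then such
elements exist over an extension of type $(j,M+M')$. By (i), a class split by
a $\nu_j$-variety vanishes over an extension of type $(j,1)$. In particular,
so does every symbol of length $j+1$.

\section{Points of degree $p$ in rational fibres}\label{points}

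The goal of this section is to prove the following

\begin{prop}\label{BU}
Let $k$ be $p$-special, $M\ge1$, and let $Y$ be a $j$-minimal $k$-variety of
dimension at most $M(p^j-1)$. Let $f\colon U\to B$ be a morphism from a dense
open subset $U\subset Y$ to a variety of dimension at most $D$. Assume that
$$
M+D<p^j .
$$
Then there are an extension $K/k$ of type $(j+1,M-1)$, an element
$a\in K^\times$ and a point $y\in U(K(\sqrt[p]{a}))$ such that $f(y)\in B(K)$.
\end{prop}

For $M=1$ the field $K$ is $k$ itself.

\begin{ntt}[The cyclic fibre power]\label{power}
The case $\dim Y=0$ is trivial. Decreasing $M$ and $D$, we may assume that
$\dim Y=M(p^j-1)$, that $f$ is dominant and that $\dim B=D$. We replace $k(B)$
by its algebraic closure in $k(Y)$ and shrink $U$ and $B$. Then $U$ and $B$
are smooth and affine, and $f$ is smooth with geometrically integral fibres of
dimension
$$
\delta=M(p^j-1)-D>0 .
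$$

The group $G=\zz/p\simeq\mu_p$ permutes cyclically the $p$ factors of the
smooth variety $T^\circ=U\times_B\dots\times_BU$, which is closed in $U^p$.
The action is free outside the diagonal $U$. By equivariant resolution of
singularities there is a smooth projective $G$-variety $T\supset T^\circ$ with
an equivariant morphism $T\to Y^p$ under which the preimage of $U^p$ is
$T^\circ$. The fixed locus $T^G$ is smooth and maps to the diagonal $Y$. One of
its components, $Z_0$, is birational to $Y$. All the others map to
$Y\setminus U$.

Let $Q$ be a smooth projective model of $T/G$. We claim that
\begin{equation}\label{claim}
I(Q)\not\subset I_{j+1}.
\end{equation}
This implies the proposition. Indeed,
$\dim Q\le pM(p^j-1)<M(p^{j+1}-1)$. By Lemma~\ref{tower}(i) the variety
$(T^\circ\setminus U)/G$ has a point over an extension $K$ of type
$(j+1,M-1)$. The fibre over this point is a $G$-torsor over $K$ with an
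equivariant map to $T^\circ$. Its first projection to $U$ gives $y$. Its map to
$B$ is $G$-invariant, so $f(y)\in B(K)$.

In the rest of the section we assume that $I(Q)\subset I_{j+1}$ and derive a
contradiction.
\end{ntt}

\begin{ntt}[A genus]\label{genus}
Take the $p$-typical formal group law $\mathcal F$ over $\ff_p[[v]]$ with
$$
[p](x)=v\,x^{p^j}+_{\mathcal F}x^{p^{j+1}},
$$
and let $\varphi\colon\LL\to\ff_p[[v]]$ classify it. Then $\varphi(I_j)=0$ and
$\varphi(v_j)=v$. The Newton polygon of $[p](x)$ has a side joining $(p^j,1)$
to $(p^{j+1},0)$. Hence $[p](x)$ has a root $\xi$ in the valuation ring
$\mathcal O$ of a finite extension of $\ff_p((v))$ with
$$
\operatorname{val}(\xi)=\frac1{p^j(p-1)},\qquad\text{where }
\operatorname{val}(v)=1 .
$$
Substituting $x=\xi$ extends $\varphi$ to a ring homomorphism
$$
\Phi\colon MU^*(BG)=\LL[[x]]/([p](x))\longrightarrow\mathcal O .
$$
The varieties involved are defined over a subfield of $k$ which embeds into
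$\mathbb C$. So $T$ has an equivariant cobordism class $[T]_G\in MU^*(BG)$. We
estimate the valuation of $\Phi([T]_G)$ in two ways.
\end{ntt}

\begin{lem}\label{integral}
We have $\operatorname{val}\Phi([T]_G)\ge1$.
\end{lem}

\begin{proof}
Let $G$ act on $E_h=\mathbb A^{h+1}\setminus0$ by scalars. The quotient
$E_h/G$ is the complement of the zero section in the line bundle
$\mathcal O_{\pl^h}(-p)$. Both its algebraic cobordism ring and the even part
of its complex cobordism ring are $\LL[x]/([p](x),x^{h+1})$. The image of
$[T]_G$ in this ring is the class of the projective morphism
$(T\times E_h)/G\to E_h/G$.

Let $P_h\supset E_h/G$ be the projective completion of the line bundle. Extend
the morphism above to a morphism $T_h\to P_h$ with $T_h$ smooth and
projective. The $\LL$-module $\Omega^*(P_h)$ is free and its intersection
pairing is unimodular. Pairing with a dual basis shows that the coordinates of
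$[T_h\to P_h]$ lie in $I(T_h)$. There is a rational map
$T_h\dashrightarrow Q$, so $I(T_h)\subset I(Q)\subset I_{j+1}$.

Restricting to $E_h/G$ and applying $\Phi$, we get
$\Phi([T]_G)\in v\mathcal O+\xi^{h+1}\mathcal O$ for every $h$.
\end{proof}

\begin{lem}\label{fixed}
We have $\operatorname{val}\Phi([T]_G)=(M+D)/p^j$.
\end{lem}

\begin{proof}
The fixed point formula (\cite{tD70}, see also \cite[Sect.~3]{Qu71}) states
that in $MU^*(BG)[x^{-1}]$
$$
[T]_G=\sum_Z (\pi_Z)_*\bigl(e_G(\mathcal N_Z)^{-1}\bigr).
$$
Here $Z$ runs through the components of $T^G$, the map $\pi_Z$ is the
projection to the point and $e_G(\mathcal N_Z)$ is the equivariant Euler class
of the normal bundle. Since $\mu_p\subset k$, this bundle is a sum of
eigenbundles $\mathcal N_{Z,i}$, $1\le i\le p-1$, defined over $k$. Its Euler
class is the product of the formal sums of $[i](x)$ with the Chern roots of
$\mathcal N_{Z,i}$. Hence $e_G(\mathcal N_Z)^{-1}$ is a polynomial in the
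cobordism Chern classes of the $\mathcal N_{Z,i}$, with coefficients in
$MU^*(BG)[x^{-1}]$ and constant term
$\prod_i[i](x)^{-\operatorname{rk}\mathcal N_{Z,i}}$.

The push-forward of a monomial in these Chern classes belongs to $I(Z)$. For
$Z\ne Z_0$ we have $I(Z)\subset I(Y\setminus U)\subset I_j$ by
\ref{degree}(i) and the minimality of $Y$. For $Z=Z_0$, a non-constant
monomial gives an element of $I(Y)$ of dimension $<\dim Y$, which also lies in
$I_j$. All these terms are killed by $\varphi$. The bundles
$\mathcal N_{Z_0,i}$ have rank $\delta$, and $[Z_0]\equiv[Y]\equiv cv_j^M$
modulo $I_j$. Therefore
$$
\Phi([T]_G)=c\,v^M\prod_{i=1}^{p-1}[i](\xi)^{-\delta}.
$$
Each $[i](\xi)$ has the same valuation as $\xi$. So the valuation of the
right-hand side is $M-\delta/p^j=(M+D)/p^j$.
\end{proof}

Since $M+D<p^j$, Lemmas \ref{integral} and \ref{fixed} contradict each other.
This proves (\ref{claim}) and Proposition~\ref{BU}.

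\section{Certificates and their descent}\label{certs}

In this section we record the vanishing of a class by a finite amount of data
and descend these data by means of Proposition~\ref{BU}.

\begin{ntt}\label{cert}
Let $\Lambda(F)$ be the exterior algebra of the $\ff_p$-vector space
$F^\times/F^{\times p}$. It maps onto $\kk_*(F)$. An element of $\Lambda^d(F)$
has \emph{rank} at most $\ell$ if it is a sum of $\ell$ decomposable elements.
For a symbol $\sigma$ and $\theta\in\Lambda(F)$ we write $\sigma\theta$ for
the product in $\kk_*(F)$.

Let $\sigma$ have length $m$, and let $e\ge m$. A \emph{$\sigma$-certificate
of level $e$ and size $(N,W)$} for $\theta\in\Lambda^d(F)$ consists of a
subspace $V\subset F^\times/F^{\times p}$ of dimension at most $N$ and a
homogeneous identity
\begin{equation}\label{identity}
\theta=\sum_{i=1}^N\tau_i\wedge\kappa_i+\sum_{\rho=1}^Wq_\rho\wedge\lambda_\rho
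\end{equation}
in the exterior algebra of $V$, such that
\begin{itemize}
\item each $\tau_i$ is decomposable of degree between $1$ and $e+1-m$, and
$\sigma\tau_i=0$;
\item each $q_\rho\in\Lambda^2V$ vanishes in $\kk_2(F)$.
\end{itemize}
Zero terms are allowed, so the level and the size may always be increased. If
$\theta$ has a $\sigma$-certificate, then $\sigma\theta=0$.

A certificate is \emph{absolute} if all $\tau_i$ are zero. It is then a
$\sigma$-certificate for every $\sigma$. For $m=e=0$ every certificate is
absolute.
\end{ntt}

\begin{ntt}\label{rules}
The following rules are immediate.
\begin{itemize}
\item[(i)] Certificates can be added, and their sizes add.
\item[(ii)] A $\sigma\{a\}$-certificate of level $e$ and size $(N,W)$ for
$\theta$ gives a $\sigma$-certificate of level $e$ and size $(N+1,W)$ for
$a\wedge\theta$.
\item[(iii)] If $d=2$, we can take $W=1$, because the $\lambda_\rho$ are
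scalars.
\end{itemize}
\end{ntt}

\begin{prop}\label{descent}
Let $k$ be $p$-special, $\sigma$ a symbol over $k$ and $\beta\in\Lambda^d(k)$
with $d\ge2$. Let $K/k$ have type $(j,M)$ with $M\ge1$. Let
$\beta_0\in\Lambda^d(K)$ have rank at most $s$, and suppose that
$\beta-\beta_0$ has a $\sigma$-certificate of level $e$ and size $(N,W)$.
Assume that
\begin{equation}\label{room}
M+(N+ds)\,p^e<p^j .
\end{equation}
Then there are an extension $K'/k$ of type $(j+1,M-1)$ and elements
$a\in K'^\times$, $\beta'\in\Lambda^{d-1}(K')$ and $\beta_0'\in\Lambda^d(K')$
such that $\beta_0'$ has rank at most $s$ and
$$
\beta-\beta_0'-a\wedge\beta'
$$
has a $\sigma$-certificate of level $e$ and size $(N+W+1,W)$.

The rank of $\beta'$ is at most $WN^{d-2}$, and at most $W$ if $d=3$. If the
given certificate is absolute, then so is the new one.
\end{prop}

\begin{proof}
Write $\beta-\beta_0$ as in (\ref{identity}). Adjoin to $k$ representatives of
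a basis of $V$ and the $ds$ entries of $\beta_0$. Over the resulting field each
$\sigma\tau_i$ is a symbol of length at most $e+1$. By \ref{norm} all these
symbols vanish over a larger finitely generated subfield $K_0\subset K$ of
transcendence degree at most
$$
N+ds+N(p^e-1)\le(N+ds)\,p^e
$$
over $k$. After adjoining finitely many $p$-th roots contained in $K$, the
identity (\ref{identity}) holds in $\Lambda(K_0)$. We do not require the
$q_\rho$ to vanish over $K_0$.

Let $Y$ be a $j$-minimal variety defining $K$. Replacing it by a cover of
degree prime to $p$, we may assume that $K_0\subset k(Y)$ and that all
$q_\rho$ vanish in $\kk_2(k(Y))$. Choose a variety $B$ with function field
$K_0$ and a morphism $f\colon U\to B$, with $U\subset Y$ dense and open, which
induces this inclusion. Only finitely many functions and relations are
involved. So we may shrink $B$ and $U$ until (\ref{identity}) and the
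equalities $\sigma\tau_i=0$ hold at every point of $B$, and the $q_\rho$
vanish in $\kk_2$ at every point of $U$.

By (\ref{room}), Proposition~\ref{BU} gives an extension $K'$ of type
$(j+1,M-1)$ and a point $y\in U(K'(\sqrt[p]{a}))$ with $z=f(y)\in B(K')$. The
element $q_\rho(z)$ is defined over $K'$ and vanishes in
$\kk_2(K'(\sqrt[p]{a}))$. By (\ref{kummer}) there is $b_\rho\in K'^\times$
such that $q_\rho'=q_\rho(z)-a\wedge b_\rho$ vanishes in $\kk_2(K')$. Put
$$
\beta_0'=\beta_0(z),\qquad\beta'=\sum_{\rho=1}^W b_\rho\wedge\lambda_\rho(z).
$$
Evaluating (\ref{identity}) at $z$ gives
$$
\beta-\beta_0'-a\wedge\beta'
=\sum_i\tau_i(z)\wedge\kappa_i(z)+\sum_\rho q_\rho'\wedge\lambda_\rho(z).
$$
This is the required certificate. Its subspace is spanned by $a$, the $b_\rho$
and the values at $z$ of the basis of $V$. The remaining assertions are clear
from the formulas.
\end{proof}

\section{Classes of bounded rank}\label{shortsec}

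In this section we prove Theorem~\ref{short}. We first show that a vanishing
class has a certificate whose size does not depend on $p$. For large $p$ such a
certificate satisfies (\ref{room}), and each descent yields one more entry of
the symbol.

\begin{ntt}[Rost's Chain Lemma]\label{chain}
We use the following part of \cite[Thm.~0.1]{HW09}. Let $k$ be $p$-special
and $s=\{a_1,\dots,a_n\}\ne0$ with $n\ge2$. Put
$\pi=\{a_1,\dots,a_{n-2}\}$. There is a smooth projective cellular variety $S$
of dimension $p^n-p$ with non-zero sections $\gamma_i,\gamma_i'$
($1\le i\le n-1$) of $p$-th powers of line bundles, which has the following
properties.
\begin{itemize}
\item[(i)] In $\kk_*(k(S))$, and hence at every point where none of the
sections vanishes,
$$
s=\pi\{\gamma_{n-1},\gamma_{n-1}'\},\qquad
\pi\{\gamma_{n-1}\}=\{\gamma_1,\gamma_1',\dots,\gamma_{n-2}'\}.
$$
\item[(ii)] The symbol $s$ vanishes at every zero of any of the sections.
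\item[(iii)] The section $\gamma_1$ belongs to $J^{\otimes p}$, where $J$ is a
line bundle with $\deg c_1(J)^{\dim S}$ prime to $p$.
\end{itemize}
\end{ntt}

\begin{lem}\label{slot}
Let $k$ be $p$-special and $\pi$ a symbol over $k$. If $\pi\{a,b,c\}=0$, then
there are $b',c'\in k^\times$ with
$$
\pi\{b,c\}=\pi\{b',c'\}\qquad\text{and}\qquad\pi\{a,b'\}=0 .
$$
\end{lem}

\begin{proof}
We may assume that $s=\pi\{b,c\}\ne0$ and $a\notin k^{\times p}$. Let $n$ be
the length of $s$, put $d=p^n-1$ and take $S$ as in \ref{chain}. Let $t$ be a
variable. The norm form $\Psi_t$ of the algebra $k(t)[w]/(w^p-t)$ is a section
of $\mathcal O(p)$ on $\pl^{p-1}$. On the $d$-dimensional variety
$S\times\pl^{p-1}$ over $k(t)$ put $\mathcal L=J\boxtimes\mathcal O(1)$. Then
$$
\deg c_1(\mathcal L)^d=\binom{p^n-1}{p-1}\deg c_1(J)^{\dim S}
$$
is prime to $p$. Let $C_t$ be the cover of degree $p$ obtained by extracting a
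$p$-th root of $\gamma_1\Psi_t$. It is a divisor in the projective completion
of $\mathcal L$.

The symbol $s\{t\}$ is non-zero over $k(t)$, but it vanishes at every point of
$C_t$. At a zero of one of the $\gamma_i,\gamma_i'$ this is \ref{chain}(ii).
At a zero of $\Psi_t$ the element $t$ is a $p$-th power. At any other point
$\{t,\gamma_1\}=-\{t,\Psi_t\}=0$, and $\{\gamma_1\}$ divides $s$.

By the localization sequence, the cobordism class of the divisor $C_t$ comes
from $\Omega_d(C_t)$. Its virtual tangent bundle is
$T_{S\times\pl^{p-1}}+\mathcal L-\mathcal L^{\otimes p}$. Since
$s_d(S\times\pl^{p-1})=0$, its additive Chern number is
$$
p\,(1-p^d)\deg c_1(\mathcal L)^d\not\equiv0\pmod{p^2}.
$$
Hence some $\nu_n$-variety maps to $C_t$, and this variety splits $s\{t\}$. By
Lemma~\ref{generic}, $C_t$ has a point over every $p$-special extension of
$k(t)$ over which $s\{t\}$ vanishes.

Embed $k(t)$ into the rational function field $k(u)$ by $t=au^p$. Then
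$s\{t\}=s\{a\}=0$ over $k(u)$. Moreover, $C_t$ becomes isomorphic to the base
change of the projective $k$-scheme $C_a$ defined by putting $t=a$. Thus $C_a$
has a $0$-cycle of degree prime to $p$ over $k(u)$, and by specialization over
$k$. So it has a $k$-point. None of $\gamma_i$, $\gamma_i'$, $\Psi_a$ vanishes
there, because $s\ne0$ and $a\notin k^{\times p}$. Therefore
$\{a,\gamma_1\}=0$ at this point. By \ref{chain}(i) we can take for $b'$ and
$c'$ the values of $\gamma_{n-1}$ and $\gamma_{n-1}'$.
\end{proof}

Until the end of the section, ``bounded'' means bounded by a function of the
integers $m,d,\ell$ alone, and ``$p$ is large'' means that $p$ exceeds such a
function. In particular, the bounds depend neither on $p$ nor on the field.

\begin{prop}\label{bounded}
Let $p$ be large and $k$ be $p$-special. Let $\sigma$ be a symbol of length
$m\ge0$, and let $\beta\in\Lambda^d(k)$, $d\ge1$, have rank at most $\ell$. If
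$\sigma\beta=0$, then $\beta$ has a $\sigma$-certificate of level $m$ and
bounded size.
\end{prop}

\begin{proof}
Denote the assertion by $P(d,m,\ell)$. We use induction on $(d,m,\ell)$ in the
lexicographic order. Each case will use only finitely many earlier ones. Note
that in a certificate of level $m$ all $\tau_i$ have degree $1$. The case
$d=1$ is trivial.

\smallskip
\emph{The case $d=2$, $\ell=1$.} Let $\beta=b\wedge c$. If $m=0$, take
$q_1=\beta$. Otherwise write $\sigma=\pi\{a\}$ and choose $b',c'$ as in
Lemma~\ref{slot}. By $P(2,m-1,2)$ the element $b\wedge c-b'\wedge c'$ has a
$\pi$-certificate of level $m-1$ and bounded size. This is also a
$\sigma$-certificate of level $m$. Since $\sigma\{b'\}=0$, we may add the term
$b'\wedge c'$ to it.

\smallskip
\emph{Elements of the form $a\wedge\beta'$.} We claim that the assertion holds
for $a\wedge\beta'$, where $\beta'\in\Lambda^{d-1}(k)$ has bounded rank. For
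$d=2$ this is $P(2,m,1)$. Let $d\ge3$. We have $\sigma\{a\}\beta'=0$. The
assertion in degree $d-1$ gives an identity of bounded size
$$
\beta'=\sum_ic_i\wedge\kappa_i+\sum_\rho q_\rho\wedge\lambda_\rho,
\qquad\sigma\{a,c_i\}=0 .
$$
Multiply it by $a$, and replace each $a\wedge c_i$ by the certificate provided
by $P(2,m,1)$. This proves the claim, and in particular $P(d,m,1)$.

\smallskip
\emph{The case $d\ge2$, $\ell\ge2$.} Write $\beta=\beta_1+\beta_2$, where
$\beta_1$ is decomposable and $\beta_2$ has rank at most $\ell-1$. The symbol
$\sigma\beta_1$ vanishes over an extension $K$ of type $(m+d-1,1)$. Then
$\sigma\beta_2$ vanishes over $K$ as well. By $P(d,m,1)$ and $P(d,m,\ell-1)$
the element $\beta_K$ has a certificate of level $m$ and bounded size $(N,W)$.
For $p>N+1$ we have $1+Np^m<p^{m+d-1}$.

Proposition~\ref{descent} with $M=1$ and $s=0$ now gives $a\in k^\times$ and
$\beta'\in\Lambda^{d-1}(k)$ of bounded rank such that $\beta-a\wedge\beta'$ has
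a certificate of level $m$ and bounded size over $k$. In particular,
$\sigma\{a\}\beta'=\sigma\beta=0$. It remains to add the certificate for
$a\wedge\beta'$ given by the claim.
\end{proof}

\begin{prop}\label{extract}
Let $p$, $k$, $\sigma$ be as in \ref{bounded}, and let $\beta\in\Lambda^d(k)$
have rank at most $\ell$. Suppose that $\sigma\beta$ is split by a
$\nu_j$-variety, where $m<j<m+d$. Then there are
$a_1,\dots,a_{j-m}\in k^\times$ and $\beta'\in\Lambda^{m+d-j}(k)$ such that
$$
\beta-a_1\wedge\dots\wedge a_{j-m}\wedge\beta'
$$
has a $\sigma$-certificate of level $j-1$ and bounded size.
\end{prop}

\begin{proof}
The class $\sigma\beta$ vanishes over an extension of type $(j,1)$. By
Proposition~\ref{bounded}, over this extension $\beta$ has a certificate of
level $m$ and bounded size $(N,W)$. Since $m<j$, we have $1+Np^m<p^j$ for
large $p$. Proposition~\ref{descent} gives $a_1\in k^\times$ and
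$\beta_1\in\Lambda^{d-1}(k)$ of bounded rank such that
$\beta-a_1\wedge\beta_1$ has a certificate of level $m$ and bounded size.

If $j=m+1$, we are done. Otherwise apply induction on $j-m$ to the symbol
$\sigma\{a_1\}$ and the element $\beta_1$, whose product is $\sigma\beta$, and
use \ref{rules}(i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{short}]
Apply Proposition~\ref{extract} with $m=0$, $d=n$ and $\ell=r$ over a
$p$-special closure of $k$. We get $\alpha=\{a_1,\dots,a_j\}\beta'$, and this
equality holds over a finite subextension. If $j=n-1$, then $\beta'$ has
degree $1$.
\end{proof}

\section{Classes of arbitrary rank}\label{longsec}

The goal of this section is to prove Theorem~\ref{main}. We use induction on
the rank, with $p$ fixed. The certificates now grow without bound, so
(\ref{room}) can hold only if $j$ grows as well. We first show that an element
of large rank in degree $2$ or $3$ can be shortened over an extension of type
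$(j,M)$ with $j$ large. Then we descend from this extension, keeping track of
the sizes. In the whole section $k$ is $p$-special, unless stated otherwise.

\begin{lem}\label{two}
Let $p\ge7$ and $j\ge1$. A sum of $j$ symbols in $\kk_2(k)$ becomes a sum of
$j-1$ symbols over an extension of type $(j,1)$. Consequently, a sum of $\ell$
symbols becomes a sum of $j-1$ symbols over an extension of type $(j,\ell)$.
\end{lem}

\begin{proof}
The second assertion follows from the first by Lemma~\ref{tower}(ii). The first
is clear for $j=1$. Assume it for $j$, and let $\omega\in\Lambda^2(k)$ have
rank at most $j+1$. Applying it twice, we obtain an extension of type $(j,2)$
and an element $\omega_0$ of rank at most $j-1$ such that $\omega-\omega_0$
vanishes in $\kk_2$. This is an absolute certificate of size $(4j,1)$.
Condition (\ref{room}) with $e=0$ reads $6j<p^j$, which is true. By
Proposition~\ref{descent} the class of $\omega$ is a sum of $j$ symbols over an
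extension of type $(j+1,1)$.
\end{proof}

\begin{ntt}\label{Adef}
Let $A(2)\ge1$ be a bound for both components of the size in
Proposition~\ref{bounded} for $(d,m,\ell)=(3,0,1)$. For $j=2,4,8,\dots$ put
$$
A(2j)=32\,j^3A(j).
$$
\end{ntt}

\begin{lem}\label{three}
The following holds for all $p$ greater than an absolute constant. Let $j\ge2$
be a power of $2$, and let $\beta\in\Lambda^3(k)$ have rank at most $j^2+1$.
Then over an extension of type $(j,A(j))$ there is an element $\beta_0$ of
rank at most $j^2$ such that $\beta-\beta_0$ has an absolute certificate of
size $(A(j),A(j))$.
\end{lem}

\begin{proof}
For $j=2$, split one summand of $\beta$ by an extension of type $(2,1)$ and
apply Proposition~\ref{bounded} to it.

Assume the lemma for $j$, and let $\beta$ have rank at most $4j^2+1$. Put
$H=4j^2A(j)$. Apply the lemma $3j^2+1$ times, each time to $j^2+1$ of the
summands, and then use Lemma~\ref{tower}(ii). This gives the case $i=0$ of the
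following statement, where $0\le i\le j$:
\begin{quote}
over an extension of type $(j+i,\,H+2Hi)$ there is $\beta_0$ of rank at most
$j^2+2ji$ such that $\beta-\beta_0$ has an absolute certificate of size
$(H+7Hi,\,H+i)$.
\end{quote}
Suppose that it holds for some $i<j$, and put $W=H+i\le2H$. The left-hand side
of (\ref{room}) with $e=0$ is at most $3A(2j)$, since $A(2j)=8Hj$. By the
Appendix we may assume that
\begin{equation}\label{ineq1}
3A(2j)<p^j\qquad\text{for all }j=2,4,8,\dots
\end{equation}
So Proposition~\ref{descent} applies. Over an extension of type
$(j+i+1,\,H+2Hi)$ it gives an absolute certificate for
$\beta-\beta_0'-a\wedge\omega$, where $\omega\in\Lambda^2$ has rank at most
$W$.

By Lemma~\ref{two}, over a further extension of type $(j+i+1,W)$ the element
$\omega$ has the same class in $\kk_2$ as an element $\omega_0$ of rank at most
$j+i\le2j$. The element $(\omega-\omega_0)\wedge a$ has an absolute
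certificate of size $(2W+4j+1,1)$. Add it to the previous one, and take
$\beta_0'+a\wedge\omega_0$ as the new $\beta_0$. The first component of the
size has increased by at most $3W+4j+2\le7H$, and the second by $1$. By
Lemma~\ref{tower}(ii) the statement holds for $i+1$.

For $i=j$ the statement implies the lemma for $2j$.
\end{proof}

\begin{ntt}\label{Rn}
Fix $n\ge4$. From now on, constants depend only on $n$, and $p$ is large in
terms of $n$. Let $\RR(k)\subset\kk_n(k)$ be the set of classes split by a
$\nu_{n-1}$-variety. It contains all symbols by \ref{norm}; for the zero symbol
take a smooth hypersurface of degree $p$ and dimension $p^{n-1}-1$. Membership
in $\RR$ is preserved by field extensions.
\end{ntt}

\begin{lem}\label{depth2}
There is a constant $C_2$ with the following property. Let $\pi$ be a symbol
of length $n-2$, and let $\omega\in\Lambda^2(k)$ have rank at most $\ell$.
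Suppose that $\pi\omega$ is a sum of two elements of $\RR(k)$. Then there is
$\omega_0\in\Lambda^2(k)$ of rank at most $2$ such that $\omega-\omega_0$ has a
$\pi$-certificate of level $n-2$ and size $(C_2\ell^2,1)$.
\end{lem}

\begin{proof}
By \ref{rules}(iii) only the first component of the size matters.

First let $\ell\le n$. By Lemma~\ref{tower} the class $\pi\omega$ vanishes over
an extension of type $(n-1,2)$. By Proposition~\ref{bounded}, over this
extension $\omega$ has a certificate of level $n-2$ whose size is bounded by a
constant. Since $p$ is large, we can apply Proposition~\ref{descent} twice,
first with $(j,M,s)=(n-1,2,0)$ and then with $(j,M,s)=(n,1,1)$. We arrive at
$k$ with an element $\omega_0$ of rank at most $2$ and a certificate for
$\omega-\omega_0$ of size $(C_1,1)$, where $C_1$ is a constant. Put
$C_2=C_1+4$.

For $\ell>n$ we use induction. By Lemma~\ref{two}, over an extension $K$ of
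type $(\ell,1)$ there is $\omega_1$ of rank at most $\ell-1$ such that
$\omega-\omega_1$ has an absolute certificate of size $(4\ell,1)$. Apply the
induction hypothesis to $\omega_1$ over $K$. Then $\omega_K$ differs from an
element of rank at most $2$ by an element with a certificate of size $(N,1)$,
where $N=C_2(\ell-1)^2+4\ell$. By the Appendix we may assume that
\begin{equation}\label{ineq2}
1+(C_2\ell^2+4)\,p^{n-2}<p^\ell\qquad\text{for all }\ell>n .
\end{equation}
So Proposition~\ref{descent} gives $\omega_2\in\Lambda^2(k)$ of rank at most
$3$ and a certificate of size $(N+2,1)$ for $\omega-\omega_2$. Since
$\pi\omega_2=\pi\omega$ and $3\le n$, the first case applies to $\omega_2$. It
remains to note that $N+2+C_1\le C_2\ell^2$.
\end{proof}

\begin{thm}\label{depth3}
Let $n\ge4$, let $p$ be large in terms of $n$, and let $k$ be $p$-special. If
$\alpha\in\kk_n(k)$ is split by a $\nu_{n-1}$-variety and is divisible by a
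symbol of length $n-3$, then $\alpha$ is a symbol.
\end{thm}

\begin{proof}
We construct functions $N(\ell)$ and $W(\ell)$, independent of $p$, for which
the following statement holds over all $p$-special fields:
\begin{itemize}
\item[$(*_\ell)$] Let $\sigma$ be a symbol of length $n-3$, and let
$\beta\in\Lambda^3(k)$ have rank at most $\ell$. If
$\alpha=\sigma\beta\in\RR(k)$, then there is a decomposable
$\beta_0\in\Lambda^3(k)$ such that $\beta-\beta_0$ has a $\sigma$-certificate
of level $n-2$ and size $(N(\ell),W(\ell))$.
\end{itemize}
This proves the theorem, because then $\alpha=\sigma\beta_0$.

For $\ell\le4n^2$, statement $(*_\ell)$ is Proposition~\ref{extract} with
$m=n-3$, $d=3$ and $j=n-1$. In this range we take $N(\ell)=W(\ell)=C_3$, where
$C_3\ge1$ is a constant. Put $C=C_2+C_3+3$.

Let $\ell>4n^2$. Let $j$ be the largest power of $2$ with $j^2<\ell$, and put
$A=A(j)$. Define
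\begin{equation}\label{recursion}
\begin{aligned}
W(\ell)&=W(\ell-1)+(C+1)A,\\
N(\ell)&=N(\ell-1)+A+CA\,W(\ell)^2 .
\end{aligned}
\end{equation}
By the Appendix we may assume that
\begin{equation}\label{ineq3}
A+(N(\ell)+3)\,p^{n-2}<p^j\qquad\text{for all }\ell>4n^2 .
\end{equation}
For $0\le i\le A$ put
$$
N_i=N(\ell-1)+A+iC\,W(\ell)^2,\qquad W_i=W(\ell-1)+A+iC .
$$
We claim that over an extension of $k$ of type $(j+i,A-i)$ there is a
decomposable $\beta_0$ such that $\beta-\beta_0$ has a $\sigma$-certificate of
level $n-2$ and size $(N_i,W_i)$. For $i=A$ the extension is trivial, and the
claim is $(*_\ell)$.

For $i=0$, apply Lemma~\ref{three} to $j^2+1$ summands of $\beta$. Over an
extension of type $(j,A)$ we get $\beta_1$ of rank at most $\ell-1$ and an
absolute certificate of size $(A,A)$ for $\beta-\beta_1$. Then apply
$(*_{\ell-1})$ to $\beta_1$.

Assume the claim for some $i<A$. By (\ref{ineq3}) we can apply
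Proposition~\ref{descent} with $d=3$ and $s=1$. It gives an extension $K$ of
type $(j+i+1,A-i-1)$, a decomposable $\beta_0'$, an element $a\in K^\times$
and an element $\omega\in\Lambda^2(K)$ of rank at most $W_i$. We now obtain
three $\sigma$-certificates of level $n-2$ over $K$.
\begin{itemize}
\item[(a)] By Proposition~\ref{descent}, the element
$\beta-\beta_0'-a\wedge\omega$ has one of size $(N_i+W_i+1,W_i)$.
\item[(b)] By (a), the class $\sigma\{a\}\omega=\alpha-\sigma\beta_0'$ is a sum
of two elements of $\RR(K)$. Apply Lemma~\ref{depth2} with $\pi=\sigma\{a\}$,
and then \ref{rules}(ii). We get $\omega_0$ of rank at most $2$ such that
$a\wedge\omega-a\wedge\omega_0$ has one of size $(C_2W_i^2+1,1)$.
\item[(c)] The element $\beta_0'+a\wedge\omega_0$ has rank at most $3$, and by
(a) and (b) its product with $\sigma$ is $\alpha$. By $(*_3)$ there is a
decomposable $\beta_0''$ such that $\beta_0'+a\wedge\omega_0-\beta_0''$ has
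one of size $(C_3,C_3)$.
\end{itemize}
Their sum is a certificate for $\beta-\beta_0''$ of size
$(N_i+CW_i^2,\,W_i+C)$. Since $W_i\le W(\ell)$, the claim holds for $i+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may replace $k$ by a $p$-special closure and assume that $\alpha\ne0$. Then
a $\nu_3$-variety $X$ which splits $\alpha$ has no rational point, so it is
$3$-minimal. By Proposition~\ref{BU} with $M=1$ and $B=\Spec k$, it has a point
over some field $k(\sqrt[p]{a})$. By (\ref{kummer}) the class $\alpha$ is
divisible by $\{a\}$. Now apply Theorem~\ref{depth3} with $n=4$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{motive}]
Let $k$ and $X$ be as in the corollary. By Semenov's theorem
\cite[Thm.~5.1]{Se16}, $X$ is a $\nu_3$-variety, and there is a non-zero class
$\alpha\in H^4(k,\mu_p^{\otimes3})\simeq\kk_4(k)$ which vanishes over an
extension $F/k$ exactly when $X_F$ has a $0$-cycle of degree prime to $p$. By
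Theorem~\ref{main}, $\alpha$ becomes a symbol over an extension $k'$ of degree
prime to $p$, and it remains non-zero there. Thus $X_{k'}$ is a norm variety of
this symbol. The Rost motive of a symbol is a direct summand of the motive of
each of its norm varieties \cite[Prop.~3.4 and Thm.~4.1]{KM13}.
\end{proof}

\begin{rem}
The restriction to $\Lambda^3$ in Theorem~\ref{depth3} comes from step (b).
There the error term $\omega$ has degree $2$, so by \ref{rules}(iii) its
certificate increases $W$ by only $1$. For an error term of higher degree the
increase depends on $W$, and our estimates no longer give (\ref{room}).
\end{rem}

\section*{Appendix}

We check that (\ref{ineq1}), (\ref{ineq2}) and (\ref{ineq3}) hold for all
values of $j$ and $\ell$ at once when $p$ is large. None of the functions $A$,
$N$, $W$ and none of the constants depends on $p$.

By \ref{Adef} we have $\log A(j)=O(\log^2j)$. So the numbers $(3A(2j))^{1/j}$
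are bounded, and (\ref{ineq1}) holds when $p$ exceeds their supremum.

For (\ref{ineq2}) it is enough that $C_2\ell^2+5<p^{\ell-n+2}$. The numbers
$(C_2\ell^2+5)^{1/(\ell-n+2)}$ with $\ell>n$ are bounded, so this holds for
large $p$.

In (\ref{ineq3}) we have $\sqrt\ell/2\le j<\sqrt\ell$. Hence
$\log A=O(\log^2\ell)$. Summing (\ref{recursion}) gives
$\log W(\ell)=O(\log^2\ell)$, and then $\log N(\ell)=O(\log^2\ell)$. Since
$\ell>4n^2$, we have $j>n$ and therefore $j-n+2\ge2j/n\ge\sqrt\ell/n$. So it
is enough that
$$
\bigl(A+N(\ell)+3\bigr)^{n/\sqrt\ell}<p .
$$
The left-hand side tends to $1$ as $\ell\to\infty$. Hence it is bounded by a
constant depending only on $n$.

\end{document}
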